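\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,times}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\bk}{\mathbf k}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Totally geodesic and totally umbilic hypersurfaces\\ in closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed hyperbolic manifold of dimension $n\geq3$ is a totally geodesic hypersurface of a closed hyperbolic $(n+1)$-manifold. No arithmeticity is assumed and no cover is taken. It follows that a closed manifold is a totally umbilic hypersurface with mean curvature $H\in[0,1)$ in some closed hyperbolic manifold exactly when it admits a hyperbolic metric. More generally, for $n\geq3$, a torsion-free convex cocompact group of isometries of $\hn$ lies in a cocompact lattice if and only if it is conjugate to a group of matrices with algebraic entries.
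\end{abstract}

\section{Introduction.}

The purpose of this paper is to decide which closed manifolds are totally geodesic, or totally umbilic with mean curvature less than one, in some closed hyperbolic manifold. Hypersurfaces are embedded. The manifolds in this introduction are connected; later they may have finitely many components.

\begin{theorem}[Geodesic Embedding Theorem]\label{embed}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq 3$ and let $T>0$. Then $M$ is isometric to a two-sided, totally geodesic hypersurface of a closed hyperbolic $(n+1)$-manifold $W$, with an embedded collar of width $T$. If $M$ is orientable, then $W$ can be chosen orientable.
\end{theorem}

For closed manifolds, this answers the question of which hyperbolic manifolds embed geodesically \cite[Question~1]{Mar}, a companion of the bounding problem of Long and Reid \cite{LR}. Martelli \cite{Mar} treated 3-manifolds tessellated by regular right-angled polyhedra. Kolpakov, Reid and Slavich \cite{KRS} treated arithmetic manifolds of simplest type, up to a finite cover in odd dimensions. Kolpakov, Riolo and Slavich \cite{KRiS} treated many manifolds glued from arithmetic pieces.

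Adams, Meeks and Ramos \cite{AMR} found the topological types of totally umbilic surfaces in hyperbolic 3-manifolds of finite volume. The closed case of their theorem extends to all dimensions.

\begin{theorem}\label{umbilic}
Let $n\geq2$ and $H\in[0,1)$. A closed $n$-manifold is diffeomorphic to a totally umbilic hypersurface with mean curvature $H$ in some closed hyperbolic $(n+1)$-manifold if and only if it admits a hyperbolic metric.
\end{theorem}

Both statements come from the next one.

\begin{theorem}[Lattice Extension Theorem]\label{lattice}
Let $n\geq3$ and let $\Delta<{\rm O}^+(n,1)$ be torsion-free and convex cocompact. The following are equivalent:
\begin{enumerate}
\item $\Delta$ is contained in a lattice.
\item $\Delta$ is conjugate to a group of matrices with algebraic entries.
\item $\Delta$ is contained in a torsion-free cocompact lattice $\Gamma$.
\end{enumerate}
In that case, $\Gamma$ can be chosen so that a given compact subset of $\hn/\Delta$ embeds in $\hn/\Gamma$.
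\end{theorem}

For $n=3$, Brooks \cite{Br} obtained cocompact extensions after a small deformation of $\Delta$. The lattices in Theorem~\ref{lattice} cannot in general be glued from arithmetic pieces, since such gluings have totally real trace fields \cite{EM}. Cusped 4-manifolds with other trace fields were found only recently \cite{Kol}.

In place of an arithmetic manifold we use an aperiodic cut-and-project arrangement of hyperplanes, a model set in the sense of Meyer (see \cite{BHP}). The main new tool is Theorem~\ref{approx}: a slowly varying function on a hyperbolic cube complex is close to the multiplicity of a compact, locally convex complex with little boundary. In Sections~\ref{secmodel} and~\ref{secinsert} we use it to build convex manifolds that contain many covers of a given one and have very little boundary. Section~\ref{secfence} records boundaries by vectors in a fixed finite-dimensional space, so that in Section~\ref{secfinal} a small boundary can be cancelled exactly. Gluing one color at a time after passing to covers is the method of Agol \cite{Agol}. Our completions of immersions are related to those of Haglund and Wise \cite{HW}, and our combination arguments are in the spirit of Baker and Cooper \cite{BC}.

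\section{Results on special groups.}

We abbreviate \emph{virtually compact special} to \emph{virtually special}.

\begin{theorem}\label{special}
Let $G$ be a word hyperbolic group.
\begin{enumerate}
\item\label{sp1} If $G$ is the fundamental group of a compact nonpositively curved cube complex, then $G$ is virtually special \cite{Agol}.
\item\label{sp2} If $G$ splits as a finite graph of virtually special groups with quasiconvex edge groups, then $G$ is virtually special \cite{Wise}.
\item\label{sp3} If $G$ is virtually special, then its quasiconvex subgroups are separable and virtually special \cite{HW}.
\item\label{sp4} Let $G$ be virtually special and let $H_1,\dots,H_s$ be a malnormal family of quasiconvex subgroups. There are finite index subgroups $\dot H_j<H_j$ with the following property. If $H_j'<\dot H_j$ is normal and of finite index in $H_j$ for each $j$, then some finite index normal subgroup of $G$ meets each $H_j$ in $H_j'$.
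\end{enumerate}
\end{theorem}

Item~\ref{sp4} follows from the Malnormal Special Quotient Theorem \cite{Wise,AGM}, because the filled group is residually finite and contains each $H_j/H_j'$ \cite{Osin}. We use it mostly in the following form; compare \cite[Theorem~3.1]{Agol}.

\begin{lemma}\label{match}
Let $Y$ have finitely many components, all with hyperbolic, virtually special fundamental groups. Consider finitely many connected subspaces whose groups form a malnormal quasiconvex family. Suppose that each subspace finitely covers a connected space, called its model. Then $Y$ has a finite cover of constant degree in which all elevations with the same model are isomorphic over that model.
\end{lemma}

\begin{proof}
In the group of each model, choose a finite index normal subgroup contained in all the relevant $\dot H_j$. Apply item~\ref{sp4} to each component of $Y$, and take disjoint copies to make the degrees equal.
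\end{proof}

In particular, two families of subspaces with equal total degree over each model can be paired off by isomorphisms in such a cover.

\section{Convex approximation in cube complexes.}\label{seccube}

Fix integers $N$ and $\kappa$. In this section $K$ denotes constants that depend only on $N$, $\kappa$ and, where one is given, a bound on valence.

\begin{definition}\label{defcomplex}
A \emph{complex} is a nonpositively curved cube complex whose hyperplanes are two-sided and colored with $N$ colors, so that:
\begin{enumerate}
\item[(a)] An edge and the edges that span a square with it at a given endpoint all have different colors.
\item[(b)] In the universal cover, any two disjoint hyperplanes are both crossed by at most $\kappa$ hyperplanes.
\end{enumerate}
It is \emph{narrow} if the edges at each vertex have different colors.
\end{definition}

By (b), a finite complex has hyperbolic fundamental groups \cite{Hagen}, and its hyperplanes of one color form a malnormal family. These hyperplanes form a narrow complex with $N-1$ colors.

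The \emph{sites} of a complex are its cubes of positive dimension. When we work with narrow complexes, vertices count as sites too. Two sites are \emph{neighbors} if they lie in a common cube; a site has at most $K$ neighbors. An \emph{immersion} is a color-preserving local isometry $A\to X$ with $A$ finite. Its \emph{multiplicity} $m_A(x)$ is the number of sites over the site $x$. A site $a$ of $A$ is \emph{deficient} if some cube containing its image does not lift to a cube containing $a$, and $d_A(x)$ is the number of deficient sites over $x$. In a \emph{weighted} complex, each site counts for a fixed positive rational number. This weight is divided by $k$ on passing to a $k$-fold cover.

Lift an immersion to a convex subcomplex $\wt A\subset\wt X$. A \emph{frontier hyperplane} is one that does not cross $\wt A$ but is dual to an edge meeting $\wt A$. Given an invariant set of these, the vertices separated from $\wt A$ only by members of the set span a convex subcomplex. We say that its quotient is obtained by \emph{adding} them. Outside the narrow case, we add only hyperplanes that cross a hyperplane of $\wt A$.

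Two frontier hyperplanes that separate a vertex from $\wt A$ must cross. Hence every new site is within two steps of an old one, and every new cube dual to an old hyperplane is a neighbor of an old edge dual to it. So adding hyperplanes multiplies by at most $K$ the valence, the maximal multiplicity, and the maximal multiplicity of the carriers of given hyperplanes.

Suppose that $A$ is narrow and that the complex $A^+$ obtained by adding all frontier hyperplanes embeds. Then the components of $A$ form a malnormal family. Indeed, two lifts preserved by an element of infinite order are crossed by infinitely many common hyperplanes. By (b), the hyperplanes separating them cross pairwise, so each meets the lift of $A^+$ containing the other.

To \emph{cut} $X$ along a color $c$, remove the open carriers of the hyperplanes of that color, and attach a separate copy of each carrier to each of its two sides. The result $X_c$ maps to $X$ by a local isometry. We call its hyperplanes of color $c$ \emph{free}. One recovers $X$ by \emph{gluing} free hyperplanes, that is, by identifying their carriers. Cutting along all colors leaves the disjoint union of the stars of the vertices.

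\begin{lemma}\label{attach}
Let $A\to X$ be an immersion and let $\cJ$ be a union of hyperplanes of $A$ of color $c$. Add, $2\kappa+1$ times in succession, all frontier hyperplanes that cross a lift of $\cJ$. Suppose that the enlarged $\cJ$ embeds in a finite cover $\overline J$ of the hyperplanes of $X$ of color $c$. Then the union of the enlarged $A$ and $\overline J\times[0,1]$ along the carrier of $\cJ$ immerses in $X$.
\end{lemma}

\begin{proof}
Let $A_0\subset\dots\subset A_k$, with $k=2\kappa+1$, be the successive lifts. Let $H$ be a frontier hyperplane of $A_k$ that crosses a lift $J$ of $\cJ$. We claim that a hyperplane $E\neq J$ crosses $J$, provided that it crosses $H$ and also crosses either $A_0$ or some lift $J'$ of $\cJ$.

Since $H$ was not added, a frontier hyperplane $H_k$ of $A_{k-1}$ separates it from $A_{k-1}$, and $H_k$ crosses $J$. Continuing, we find $H_1,\dots,H_k$ that cross $J$ and separate $H$ from $A_0$. If $E$ crosses $A_0$, it crosses all of them. If $E$ crosses $J'\neq J$, then at most $\kappa$ of them cross $J'$. The others separate $J'$ from $H$, and so cross $E$. In both cases (b) proves the claim.

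The claim applies to every hyperplane of $A_k$. In particular, $H$ crosses only one lift of $\cJ$. Consequently, frontier hyperplanes that cross different lifts do not cross each other. A new edge at an old vertex is dual to such an $H$. Hence the new edges have distinct images, and every square that a new edge spans in $X$ with an edge of the union lies in $\overline J\times[0,1]$. This is the link condition for a local isometry.
\end{proof}

\begin{proposition}[Packing]\label{pack}
Let $X$ be finite and let $A\to X$ be an immersion of bounded valence with $m_A\leq m$. Mark some hyperplanes of $A$ whose carriers have total multiplicity at most $\beta$. Then, for some $k$, a $k$-fold cover $\wh A$ of $A$ lifts, injectively on sites, to a cover $\wh X$ of $X$ of constant degree at most $Kkm$. Moreover, the hyperplanes of $\wh X$ that contain marked hyperplanes of $\wh A$ contain no unmarked ones, and their carriers have multiplicity at most $Kk\beta$.
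\end{proposition}

\begin{proof}
We use induction on $N$, and divide all multiplicities by the current degree over $A$. The inductive hypothesis gives the following \emph{closing operation} on a union $\cJ$ of hyperplanes of color $c$ with multiplicity at most $\mu$.

Enlarge $A$ as in Lemma~\ref{attach}. Regard $\cJ$ as a narrow complex, add all its frontier hyperplanes, and mark in it the traces of the marked hyperplanes of $A$. By induction, a cover of $\cJ$ embeds as a malnormal family in a cover $\overline J$ of multiplicity at most $K\mu$. Apply Lemma~\ref{match}, with the components of $\cJ$ as models, to pass to covers of $A$ and $\overline J$ in which the two preimages of $\cJ$ are isomorphic. Now attach $\overline J\times[0,1]$ by Lemma~\ref{attach}. The members of $\cJ$ become \emph{closed}, meaning that they cover hyperplanes of $X$, and closed hyperplanes stay closed. The bounds $m$ and $\beta$ become $K(m+\mu)$ and $K(\beta+\mu)$. By the inductive hypothesis, $\overline J$ does not join a marked trace to an unmarked one.

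First apply this operation to the marked hyperplanes of each color in turn. They are then all closed, so any lift that is injective on sites satisfies the last assertion. We may therefore forget the marks.

We now use a second induction, on the number of colors along which $X$ has not been cut. If there are none, $X$ is a union of stars and each component of $A$ has at most $K$ sites. Its image shares a site with the images of at most $Km$ other components. A greedy assignment places all the components in $Km+1$ copies of $X$.

Otherwise, let $c$ be an uncut color, and close all hyperplanes of $A$ of color $c$. By induction, a cover of $A_c$ lifts, injectively on sites, to a cover $Y$ of $X_c$ of multiplicity at most $Km$. Each free hyperplane of $Y$ of color $c$ either is a hyperplane of this cover of $A_c$, or is dual to none of its edges. For the first kind, take the hyperplanes of $A$ as models; for the second kind, take those of $X$. For each kind, the two sides of a model have equal total degree. After applying Lemma~\ref{match}, we can glue in pairs. The result is a cover of $X$ containing a cover of $A$, as required.
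\end{proof}

The next lemma glues a definite fraction of two families of free hyperplanes, when they have a common cover up to a small error.

\begin{lemma}\label{round}
There is $\theta=\theta(N,\kappa)>0$ with the following property. Let $F^+$ and $F^-$ be disjoint unions of free hyperplanes of color $c$ in a finite complex $A$. Let $V$ be a weighted narrow complex immersed in both, with $m_V\leq2$ and $d_V\leq\beta$ for both immersions. Then there is an immersion $A'\to A$, obtained from a finite cover by deleting open carriers of weighted multiplicity at most $K\beta$, in which:
\begin{enumerate}
\item Some entire free hyperplanes over $F^+$, and some over $F^-$, are both isomorphic to one finite cover of $V$.
\item With the weight of $A'$, these hyperplanes have multiplicity $\theta m_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Immerse two copies of $V\times[0,1]$ in the carriers of $F^+$ and $F^-$. Add the frontier hyperplanes that cross the two central hyperplanes, and mark them. They arise from deficient sites of $V$, so they have multiplicity at most $K\beta$. Apply Proposition~\ref{pack}, and adjoin copies of $A$ to give the cover the degree required in item~2. Delete the open carriers of the hyperplanes containing marked ones. No edge of either cover of $V\times[0,1]$ is deleted, while every edge by which its central hyperplane could continue is deleted. So both covers of $V$ have become unions of entire hyperplanes. Lemma~\ref{match} makes them isomorphic.
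\end{proof}

\begin{theorem}[Convex Approximation Theorem]\label{approx}
For every $\eta>0$ there is $\ve=\ve(\eta,N,\kappa)>0$ with the following property. Let $X$ be a narrow complex, possibly infinite. Let $w$ be a finitely supported function from its sites to $[0,1]$ that changes by at most $\ve$ between neighbors. Then there is a weighted immersion $A\to X$, with image in the support of $w$, such that $|m_A-w|\leq\eta$ and $d_A\leq\eta$ at every site.
\end{theorem}

\begin{proof}
We write $o(1)$ for quantities that tend to zero uniformly with $\ve$. We use induction on $N$, and then on the number of uncut colors. If $X$ is a union of stars, take each star with multiplicity slightly below the minimum of $w$ on it.

Otherwise, let $c$ be an uncut color and pull $w$ back to $X_c$. Induction gives $A\to X_c$ with $m_A=w+o(1)$ and $d_A=o(1)$. Discard the components that lie over the unattached side of a carrier of color $c$; all their sites are deficient. We shall glue free hyperplanes of $A$ in several rounds. Let $Z$ be the union of the hyperplanes of $X$ of color $c$. Before each round, the unglued hyperplanes $F^+$ and $F^-$ on its two sides both have multiplicity $u+o(1)$ over $Z$, where $u$ changes by $o(1)$ between neighbors. Their deficient sites have multiplicity $o(1)$. Initially $u=w$.

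Fix $\gamma>0$. The fiber product $F^+\times_ZF^-$ is a narrow complex with $N-1$ colors, immersed in both factors. Apply the inductive hypothesis to the function $\gamma/\max(u,\gamma)$ on it. Multiply the weight of the resulting complex $V$ by the weight of $A$, and divide it by $\gamma$. Over either of $F^\pm$ we then have
$$m_V=\frac{u}{\max(u,\gamma)}+o(1),\qquad d_V=o(1).$$
Apply Lemma~\ref{round} and glue along the two copies of the cover of $V$. The new complex immerses in $X$. It satisfies the same hypotheses, with $u$ replaced by $u\bigl(1-\theta u/\max(u,\gamma)\bigr)$.

After a number of rounds depending only on $\gamma$ and $\theta$, we have $u\leq\gamma$. Remove the unglued carriers. The conclusion then holds with error $K\gamma+o(1)$, and $\gamma$ was arbitrary.
\end{proof}

\section{Fences, foams and the gluing of cells.}\label{secfence}

From now on $n\geq2$, $\bk\subset\mathbb R$ is a number field, and $q$ is a quadratic form over $\bk$ of signature $(n,1)$. Let $S$ be a finite set of places containing the archimedean ones, and let $\Lambda<{\rm O}^+(q,\bk)$ be $S$-arithmetic. We assume that $\Lambda$ is \emph{suitable}: either $q$ is definite at some real place, or it has signature $(n,1)$ at two real places besides the given one. The group $\Lambda$ is usually not discrete in ${\rm O}^+(n,1)$. We write $\cN_r$ for closed $r$-neighborhoods.

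Call a hyperplane $v^\perp$, with $v\in\bk^{n+1}$, \emph{admissible} if $q$ is definite on $v^\perp$ at some real place. Admissible hyperplanes are dense by weak approximation; in the second case, take $v$ timelike at another place.

Let $Z$ be the product of the symmetric spaces and Bruhat--Tits buildings of ${\rm O}(q)$ at the places of $S$ other than the given one. It is CAT(0), and $\Lambda$ acts properly on $\hn\times Z$. For an isotropic $x\in\bk^{n+1}$, let $\|x\|_{p,z}$ be the product over all places of the norms determined by $(p,z)$. Its logarithm is a sum of multiples of Busemann functions, with coefficient one at the real places of signature $(n,1)$. By the product formula, $\|x\|\,\|x'\|$ is bounded below when $x,x'$ span different lines. So, for a small constant $c_0$, at most one line contributes at each point to the Lipschitz function
$$h(p,z)=\max\Bigl(0,\ \max_x\log\frac{c_0}{\|x\|_{p,z}}\Bigr).$$
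For fixed $z$, the set $\{h>0\}$ is a union of disjoint horoballs. By reduction theory \cite{Borel}, $\Lambda$ acts cocompactly on each set $\{h\leq t\}$. If $q$ is anisotropic, then $h=0$.

If $h(p,z)>0$, let $\psi(p,z)$ be obtained from $z$ by moving a distance $h/2$ away from $x$ in each of the two additional hyperbolic factors. Otherwise put $\psi(p,z)=z$. Then $h(p,\psi(p,z))=0$, and for $d(z,z')\leq1$,
\begin{equation}\label{retr}
d\bigl(\psi(p,z),\psi(p',z')\bigr)\leq d(p,p')+Ke^{h(p,z)/2}d(z,z').
\end{equation}

\paragraph{Labels.}
Fix a small $\delta$ and a large $\rho$, depending only on $n$. Choose a deep torsion-free normal subgroup $\Lambda_0$ of finite index in $\Lambda$. Choose a compact $n$-connected Riemannian manifold $E$ on which $\Lambda/\Lambda_0$ acts freely and isometrically, for instance a Stiefel manifold. After rescaling $E$, every nontrivial element of $\Lambda$ moves every point of $\{h\leq1\}\times E$ by more than $10n\rho$. We extend $h$ and $\psi$ trivially over the factor $E$.

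A \emph{label} $i$ consists of a unit vector at a point $p_i\in\hn$ and a point $z_i\in Z\times E$ with $h(p_i,z_i)\leq1$. We require the hyperplane $H_i$ normal to this vector to be admissible. Fix a $\Lambda$-invariant set of labels, with finitely many orbits, that is $\delta$-dense over $\{h=0\}$. The orbits, in a fixed order, are the \emph{colors} of labels. Two labels are \emph{adjacent} if their points $(p_i,z_i)$ are less than $\rho$ apart.

The members of a connected set of at most $n+1$ labels have different colors. So, after a perturbation, their normals are linearly independent. A \emph{stratum} is a connected set $\sigma$ of labels such that $Y_\sigma=\bigcap_{i\in\sigma}H_i$ is nonempty; then $\dim Y_\sigma=n-|\sigma|$. Let $\Lambda_\sigma<\Lambda$ be the subgroup fixing the normals of $\sigma$, and choose base points $o_\sigma\in Y_\sigma$ equivariantly. There are finitely many orbits of strata.

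\paragraph{Fences.}
Let a discrete torsion-free group $\Delta<\Lambda$ act cocompactly on a closed convex set $C$. We say that $C$ is \emph{$\lambda$-controlled} if there is an equivariant $\lambda$-Lipschitz map $\varphi\colon C\to Z\times E$ with $h(p,\varphi(p))\leq\lambda$. This always holds for some $\lambda$.

Let $Q\subset C$ be nonempty, closed and convex, with nearest point projection $\pi_Q$. To each $p\in\partial\cN_R(Q)$ associate its outward normal and the point $\psi(p,\varphi(\pi_Qp))$. The \emph{fence} $\cL(Q)$ is the set of labels that are $\delta$-close to one of these pairs. Let $P(Q)$ be the intersection of their inner half-spaces. The \emph{type} of $i\in\cL(Q)$ is the pair $(i,D)$, where $D$ consists of the labels of $\cL(Q)$ reached from $i$ by chains of crossing hyperplanes with decreasing colors. The set $D$ determines the types of its members. There are finitely many $\Lambda$-orbits of types.

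\begin{lemma}\label{fence}
If $R$ is large in terms of $\lambda$, then:
\begin{enumerate}
\item $\cN_{R-1}(Q)\subset P(Q)\subset\cN_{R+1}(Q)$, and labels of $\cL(Q)$ whose outer half-spaces meet are adjacent.
\item\label{count} The number of facets of $P(C)/\Delta$ is at most $K(R)\vol\bigl((\cN_1(C)\setminus C)/\Delta\bigr)$.
\item\label{incl} There are compact convex sets $Q_\alpha\subset C$ and signs $s_\alpha$, permuted freely by $\Delta$ with finitely many orbits, such that for every type $t=(i,D)$,
$$F_t(C)=\sum_\alpha s_\alpha F_t(Q_\alpha).$$
Here $F_t(Q)$ is the indicator function of $P(Q)\cap H_i$ if $i$ has type $t$ in $\cL(Q)$, and is zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusions hold because $\delta$ is small. Each outer half-space is at distance at least $1/2$ from $\cN_{R-1}(Q)$, so its projection there has bounded diameter. If two of them meet, the corresponding points $p,p'$ are therefore a bounded distance apart, and $d(\pi_Qp,\pi_Qp')\leq Ke^{-R}$. Since $h(p,\varphi(\pi_Qp))\leq\lambda+R$, the last term of \eqref{retr} tends to zero as $R\to\infty$. This proves item~1. It also bounds the number of fence labels based in a unit ball, which gives item~\ref{count}.

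Take a locally finite, $\Delta$-invariant family of large balls, such that every ball of a given radius $r$ that meets $C$ lies in one of them. For a finite subfamily $\alpha$, let $Q_\alpha$ be the intersection of its members with $C$, so that $Q_\varnothing=C$. If $r$ is large, $F_t(Q)$ depends only on $Q\cap B(p_i,r)$. Inserting or removing one fixed member containing $B(p_i,r)$ therefore cancels the terms of $\sum_\alpha(-1)^{|\alpha|}F_t(Q_\alpha)$ in pairs. This is item~\ref{incl}.
\end{proof}

\paragraph{Systems and foams.}
We extend the facets of fences to manifolds in which all their intersections are recorded.

\begin{definition}\label{defsystem}
A \emph{system}, on a set of strata closed under enlargement, consists of:
\begin{itemize}
\item complete manifolds $M_\sigma$ modelled on $(\Lambda_\sigma,Y_\sigma)$, with virtually special fundamental groups and with chosen compact convex cores $C_\sigma$;
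\item embeddings $M_\tau\subset M_\sigma$ for $\sigma\subset\tau$, compatible with each other and with the charts;
\item a finite set of \emph{marks}, each a compatible family of maps $Y_\sigma\to M_\sigma$ that are local inverses of charts and send $o_\sigma$ into $C_\sigma$.
\end{itemize}
We require the following in the universal cover of each $M_\sigma$, where $d=\dim Y_\sigma$ and a lifted mark is placed at the image of $o_\sigma$.
\begin{enumerate}
\item[(S1)] Distinct lifted marks are at least $R_d$ apart. A lift of $M_\tau$ within $R_d$ of a lifted mark is the image of $Y_\tau$ under that mark. Lifts of $M_\tau$ and $M_{\tau'}$ within $R_d$ of each other either contain a common lift of $M_{\tau\cup\tau'}$, or are images under one lifted mark.
\item[(S2)] On a lift of $M_\tau$, the projections to the lifts of $C_\tau$ and of $C_\sigma$ differ by a bounded amount.
\end{enumerate}
Here $R_0\gg\dots\gg R_{n-1}\gg1$ depend only on the labels. Our systems are equivariant under $\Lambda$, or under a subgroup that permutes the marks.
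\end{definition}

The \emph{foam} $\Phi_\sigma$ is obtained as follows. Take a ball $B\subset Y_\sigma$ meeting every $Y_\tau$ with $\tau\supsetneq\sigma$, and one copy of $B$ for each mark. Glue these copies and the manifolds $M_\tau$ together by the marks and the embeddings. The foam $\Phi(Q)$ is obtained in the same way from the strata contained in $\cL(Q)$, with $B$ a bounded neighborhood of $\cN_R(Q)$ meeting all of them. For $Q=C$ we take the quotient by $\Delta$. We call $B$ the \emph{base}.

\begin{lemma}\label{foam}
Let $\Phi$ be a component of $\Phi_\sigma$ or of $\Phi(Q)$.
\begin{enumerate}
\item\label{f1} The developing map embeds $\wt\Phi$ uniformly quasi-isometrically. For $\Phi_\sigma$, its image satisfies {\rm(S1)}.
\item\label{f2} The holonomy group is convex cocompact. The convex hull of the lifted cores and bases lies within bounded distance of their union, and satisfies {\rm(S2)}.
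\item\label{f3} Start from a base with hyperbolic, virtually special groups. Attach manifolds $M_\tau$ in order of increasing dimension, each along the part of its foam that is already present. The resulting groups are hyperbolic and virtually special, and the components of each $\Phi_\sigma$ present are quasiconvex in them.
\end{enumerate}
The bounds depend only on the labels and on the bounds in {\rm(S2)}.
\end{lemma}

\begin{proof}
The flats have finitely many relative positions. Hence, if two of them pass within $r$ of a point, then their intersection, or the base point when they are disjoint, is within $r+K$ of it. Suppose that $r$ is small compared with the constants $R_d$ involved. Applying (S1) at most $n$ times, we see that the lifts meeting a ball of radius $r$ in $\wt\Phi$ all contain one lift, or are all attached to one lift of the base. Their union develops homeomorphically, and uniformly quasi-isometrically, onto the corresponding union of convex sets. Geodesics of $\wt\Phi$ therefore develop to local quasigeodesics, and so to quasigeodesics. Points with nearby images thus lie in one such ball. Since $R_{d-1}\gg R_d$, this proves item~\ref{f1}.

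By (S2), the projections to the cores and the identity on the bases fit together into a coarsely Lipschitz retraction of $\wt\Phi$. So the union of the cores and bases is quasiconvex. The retraction is constant on the segment from a point of a lift of $M_\tau$ to its projection. That segment therefore leaves a neighborhood of the hull after bounded time. This proves item~\ref{f2}.

Each attachment in item~\ref{f3} is a bipartite graph of groups. Its edge groups are quasiconvex and malnormal on the side of $M_\tau$, by item~\ref{f2} and (S1). They are quasiconvex on the other side by induction. The new groups are therefore hyperbolic, with quasiconvex vertex and edge groups \cite{BF,Kap}, and they are virtually special by Theorem~\ref{special}. The part of $\Phi_\sigma$ that is present either is unchanged, or becomes a sub-graph of groups with the same edge groups and with quasiconvex vertex groups. In the second case, a geodesic between two of its elements passes near the intervening edge cosets, which belong to it. Hence it is quasiconvex.
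\end{proof}

\paragraph{Cells.}
A \emph{cell} is a complete, convex cocompact hyperbolic $n$-manifold with convex polyhedral boundary and charts in $\Lambda$. Each facet has a type $(i,D)$ and a map to $M_i$ of finite degree, subject to two conditions:
\begin{itemize}
\item The facets through a point have the labels of a stratum $\sigma$ and the types given by one fence, and their maps are induced by one chart of $M_\sigma$.
\item For $j\in D$, a facet of type $(i,D)$ maps to $M_{\{i,j\}}$ exactly where it meets a facet with label $j$.
\end{itemize}
The \emph{boundary vector} $b$ of a union of cells assigns to each orbit of types $(i,D)$ a function on $M_i$. Its value at a generic point is the number of facets over that point with the cell on the inner side, minus the number with the cell on the outer side.

A mark makes $P(Q_\alpha)$ into a cell, and likewise the marks give cells covering $P(C)/\Delta$. If a finite cover of $\Phi(Q)$ is embedded in a convex cocompact manifold, then cutting along its hypersurfaces produces cells. Their new facets contribute zero to $b$ in total.

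We give each cell a compact convex core, equal to the cell if the cell is compact. We assume that on each facet the projections to this core and to $C_i$ differ by a bounded amount. We also assume that facets passing very close to a point have a common point nearby. This holds uniformly in the examples above, by (S1).

\begin{lemma}[Gluing]\label{glue}
Consider finitely many cells whose total boundary vector is zero.
\begin{enumerate}
\item\label{g1} If their groups are virtually special, then covers of them of one common degree glue to a complete manifold without boundary. It has charts in $\Lambda$ and virtually special groups. The convex hull of the cores lies within bounded distance of their union.
\item\label{g2} Suppose that all the cells are compact. Then some of them may be copies of a cell $P(C)/\Delta$, with $\Delta$ arbitrary and $R$ large. The covers can be chosen trivial over these copies. The resulting groups are virtually special if $\Delta$ is.
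\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be the largest color of a facet. A facet of color $c$ and type $(i,D)$ meets only facets with labels in $D$. It therefore covers a component of $M_i$ cut along the $M_{\{i,j\}}$, $j\in D$. Take these components as models. Since $b=0$, the total degrees on the two sides agree. Facets of color $c$ are disjoint and totally geodesic, so they form a malnormal quasiconvex family. By Lemma~\ref{match}, they can be paired off in a cover. Paired facets have the same neighboring facets, on the same sides, and these neighbors continue one another within the same hyperplanes. Gluing therefore gives convex manifolds that satisfy the two local conditions for cells, with $b=0$ and with no facets of color $c$.

A facet passing very close to a glued facet meets it, and so continues across it. Thus the assumption on nearby facets persists, with a smaller constant. Facets of one color are therefore uniformly separated at each stage, and a unit ball meets boundedly many of the original cells. Consequently, the projections of the cells fit together into a uniformly coarsely Lipschitz retraction of the universal cover. The union of the cores is thus uniformly quasiconvex. So the new groups are convex cocompact, and they are virtually special by Theorem~\ref{special}. Repeating this for each color proves item~\ref{g1}.

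For item~\ref{g2} we cone off, as in \cite{MS}. Each end of $\hn/\Delta$ has a metric $dt^2+e^{2t}(g+O(e^{-2t}))$, where $g$ is a metric on a closed manifold. For large $t_0$, the metric $4e^{2t_0}g$ is CAT(1). Hence the cone $dt^2+4e^{2t_0}\sinh^2(t-t_0)\,g$ is CAT($-1$); see \cite{BH}. At some $t\gg t_0$, we can interpolate from the cone to the original metric with curvature at most $-1/2$. Choose $R$ so that the fence lies beyond this region. Replace $P(C)/\Delta$ by the disjoint union of these coned ends, truncated by the fence. They are simply connected.

All spaces in the gluing are now compact and locally CAT($-1/2$), with locally convex facets. So the argument above applies. At the end, each cone occurs equally often. Remove the cones and restore copies of the inner part of $P(C)/\Delta$. Cutting the result along the glued facets, in order of increasing color, gives a quasiconvex hierarchy. The last assertion follows from Theorem~\ref{special}.
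\end{proof}

\section{Construction of almost closed manifolds.}\label{secmodel}

In this section and the next we construct sequences of objects, indexed by a suppressed parameter $\nu\to\infty$. The word \emph{bounded} and the symbol $o(1)$ refer to $\nu$.

Let $G'$ be the product of the groups ${\rm O}(q,\bk_s)$ over the places of $S$ other than the given one, with a left-invariant metric. Fix $z_0\in Z$ and write $h(p,y)=h(p,yz_0)$ for $y\in G'$. Let $\mathcal V$ be a finite union of $\Lambda$-orbits of normals to admissible hyperplanes. Let $\Omega$ be a large ball, of generic radius, in the product of the spaces $\bk_s^{n+1}$ over the same places. Define
$$\omega(y)=\{v^\perp\mid v\in\mathcal V,\ y^{-1}v\in\Omega\},\qquad y\in G'.$$
We use two properties of these arrangements.
\begin{enumerate}
\item[(A1)] The set $\{(p,y,H)\mid p\in H\in\omega(y)\}$ is compact modulo $\Lambda$, because each $v^\perp$ is anisotropic \cite{Borel}. So $h$ is bounded on the hyperplanes, and there are finitely many local patterns of each radius. Two of the hyperplanes are never asymptotic, since their common ideal point would be a rational isotropic line. Hence disjoint ones are uniformly separated.
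\item[(A2)] If $\mathcal V$ and $\Omega$ are large, then every hyperplane through a point $p$ with $h(p,y)\leq2$ is $\delta$-close at $p$ to a member of $\omega(y)$. This follows from density and cocompactness. In particular, a geodesic on which $h$ is bounded is crossed almost orthogonally at bounded intervals.
\end{enumerate}
Choose a finite index subgroup $\Lambda_1<\Lambda_0$ that reverses none of these hyperplanes, and is so deep that nearby members of $\omega(y)$ lie in different $\Lambda_1$-orbits. These orbits are the colors used for cube complexes below. From now on, in this section and the next, $\Lambda_\sigma$ means $\Lambda_\sigma\cap\Lambda_1$.

Let $\cC(y)$ be the CAT(0) cube complex dual to $\omega(y)$ \cite{Sag}. Given a cube of positive dimension, consider the closed half-spaces that contain at least one of its vertices. They intersect pairwise, and all but finitely many contain a given point. The projection of that point to the farthest of them is within a universal distance of all of them. Call any point with this last property a \emph{location} of the cube. By (A2), applied inside a dual hyperplane, the points within $r$ of all these half-spaces form a set of diameter bounded in terms of $r$. Thus neighbors have nearby locations, and Definition~\ref{defcomplex}(a) holds. If the hyperplanes of a stratum $\sigma$ belong to $\omega(y)$, their intersection $\cC_\sigma(y)$ in $\cC(y)$ is narrow, and locations make it uniformly quasi-isometric to $Y_\sigma$.

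A \emph{chord} is a segment joining the locations of two edges at one vertex. No hyperplane crosses a chord almost orthogonally far from its ends. So, apart from end segments of bounded length, a long chord lies in one horoball of $\{h>0\}$. By thinness of triangles, this horoball is the same for all long chords at a vertex, and the locations of the edges at that vertex lie near its horosphere.

\begin{definition}
A finite cube complex is \emph{modelled} if each vertex of its universal cover has a \emph{germ} $(y,u)$, with $u$ a vertex of $\cC(y)$, as follows. Its star is identified with the subcomplex spanned by some of the edges at $u$. The germs are equivariant for a holonomy in $\Lambda_1$. The germs at the two ends of an edge assign to it the same hyperplane, from opposite sides, and satisfy $d(y,y')=o(1)$. Their arrangements and remaining half-spaces agree within a distance tending to infinity from the location of the edge.
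\end{definition}

A \emph{sheet} is a $\Lambda_1$-translate of the universal cover of a component, with its germs. Its \emph{hull} is the convex hull of its locations. A sheet is \emph{$r$-complete} at $p$ if, for a germ $y$ of one of its edges located near $p$, it contains all sites of $\cC(y)$ located within $r$ of $p$. We use the same terms for narrow complexes modelled on $\cC_\sigma(y)$, with group $\Lambda_\sigma$.

\begin{lemma}\label{sheet}
For large $\nu$, the following hold with uniform constants in every sheet.
\begin{enumerate}
\item Definition~\ref{defcomplex}{\rm(b)} holds. A location of a site is near every half-space of the sheet that contains the site.
\item\label{sh2} Let an edge be located at $p$. Every site located near $p$, and every hyperplane passing near $p$, is reached from that edge by a path of bounded length whose edges are located near $p$. In particular, the germs there agree near $p$, and distinct sites there represent distinct cubes.
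\item\label{sh3} The hull lies within bounded distance of the union of the chords. Hence the holonomy is faithful and convex cocompact.
\end{enumerate}
\end{lemma}

\begin{proof}
Two hyperplanes with a common carrier vertex are in the same position as in the germ at that vertex. Any two disjoint hyperplanes of the sheet are joined by a nested chain of such pairs. So the map to half-spaces of $\hn$ preserves crossing and nesting, and disjoint hyperplanes are uniformly separated. Hyperplanes of one color are disjoint, so a ball meets boundedly many hyperplanes. Those crossing two disjoint hyperplanes pass near the midpoint of the common perpendicular, which proves (b). Every half-space containing an edge contains one that is dual to an edge at one of its endpoints. This completes item~1.

For item~\ref{sh2}, take a combinatorial geodesic. By item~1, all the hyperplanes it crosses pass near $p$, so it has bounded length. Inductively, $p$ is near all the half-spaces of the germ at the current vertex, and near the next hyperplane. So $p$ is near the location of the next edge.

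For item~\ref{sh3}, join two locations by the path of chords along a combinatorial geodesic. Among any $N+1$ consecutive hyperplanes, two are disjoint. Both this path and the segment between its ends pass near their common perpendicular. The path thus splits into pieces with boundedly many chords and with ends near the segment. By thinness of polygons, the segment lies near the path.
\end{proof}

\begin{proposition}\label{bulk}
There are weighted modelled complexes $X$ whose sites equidistribute in the space of pairs $(y,\text{site of }\cC(y))$ modulo $\Lambda_1$. For each $r$, they are $r$-complete at the locations of all their sites, except for a set of weight $o(1)$.
\end{proposition}

\begin{proof}
Haar measure gives this space a finite measure, by (A1). For each $r$ and almost every pair, the arrangement within $r$ of the location is constant on a neighborhood of $y$.

We start with all colors cut. At each vertex of $\cC(y)$ with long chords, partition the edges by a randomly placed cubical grid of large mesh on the horosphere. At the other vertices use the trivial partition. Each part spans a star. Take a large random sample of these stars, and let the mesh tend to infinity. The sites equidistribute. Only a weight $o(1)$ of them are deficient relative to the cut complex of $\cC(y)$. We now glue the colors one at a time, preserving these two properties.

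Let $F^\pm$ be the unglued hyperplanes on the two sides of the color $c$. Suppose that both equidistribute, with the same constant density $u>0$; initially $u=1$. Consider pairs consisting of a sheet of $F^+$ and a sheet of $F^-$ in the same hyperplane of $\hn$. Modulo $\Lambda_1$, the first members of these pairs form an infinite cover $\wh F$ of $F^+$.

Let $f(g)=\max(0,1-d(1,g)/\delta')$, where $\delta'$ is small. Call a site $a$ of $F^+$ or $F^-$ \emph{good} if:
\begin{itemize}
\item no site within $r$ steps of $a$ is deficient;
\item the arrangement within $r$ of its location is constant on the ball of radius $2\delta'$ about its germ $y_a$;
\item the weighted sum of $f(y_a^{-1}y_b)$, over the sites $b$ on the other side that represent the same cube, is at most $(1+\delta')u\int f$.
\end{itemize}
Call a site of $\wh F$ good if it is a good site $a$ and the second sheet has a good site $b$ representing the same cube. This $b$ is unique by Lemma~\ref{sheet}. At such a site, let $w$ be the minimum of $f(y_a^{-1}y_b)$ and $\ve$ times the number of steps to a site that is not good. Put $w=0$ elsewhere.

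Choose $\eta$ small, then $\ve$ as in Theorem~\ref{approx}, then $r$ large, then $\delta'$ small, and finally $\nu$ large. Then $w$ satisfies the hypothesis of Theorem~\ref{approx}. By equidistribution, the weighted sum of $w$ over a site of either $F^+$ or $F^-$ is close in mean to $u\int f$. By construction, it never exceeds $(1+\delta')u\int f$. The support of $w$ has weight at most $Ku\int f$ over each site. Theorem~\ref{approx} gives a complex $V$ immersed in the support of $w$, and hence in both $F^+$ and $F^-$. Normalize its weight by $u\int f$, and let the parameters vary slowly with $\nu$. On both sides we get $m_V\leq2$, $m_V\to1$ in mean, and $d_V=o(1)$ uniformly.

Apply Lemma~\ref{round} and glue. The germs at the ends of a new edge are $\delta'$-close and agree within distance $r$, so the result is modelled. Its unglued hyperplanes equidistribute with density $(1-\theta)u$. Repeat this a slowly increasing number of times, and remove the carriers that remain unglued.

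After the last color, only a weight $o(1)$ of the sites are deficient. By (A2), any two sites of $\cC(y)$ are joined by a chain of neighbors. This gives the statement on completeness.
\end{proof}

\begin{lemma}\label{volume}
Let a weighted modelled complex have bounded total weight. Suppose that, for each $r$, it is $r$-complete outside a set of sites of weight $o(1)$. Suppose also that the locations at each vertex are connected by steps of bounded length. Then its hull $C$ is $\lambda$-controlled for a bounded $\lambda$, and the weighted volume of $\cN_1(C)\setminus C$ in the quotient is $o(1)$.
\end{lemma}

\begin{proof}
At a vertex with $m$ edges, the points of chords at height $t$ in the horoball lie in at most $Kme^{-t}$ unit balls. By Lemma~\ref{sheet}, the part of $\cN_1(C)$ farther than $T$ from all locations has weighted volume at most $Ke^{-T}$. The locations of $\cC(y)$ accumulate at every ideal point. So the $T$-ball about a location lies in $C$, except for sites of weight $o(1)$. Letting $T\to\infty$ proves the volume statement.

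Send a point $p$ near a chord with germ $y$ to $\psi(p,yz_0)$. If chords at two different vertices pass near $p$, then so does a hyperplane of the first germ. In that case $h(p,y)$ is bounded and the two germs are close, by Lemma~\ref{sheet}. By \eqref{retr}, the map is coarsely Lipschitz. Taking barycenters in $Z$ over unit balls makes it Lipschitz and keeps $h$ bounded. The component in $E$ can be constant, since the holonomy lies in $\Lambda_0$.
\end{proof}

\section{Inserting a prescribed manifold.}\label{secinsert}

\begin{proposition}\label{insert}
Let a discrete, torsion-free, virtually special group $\Delta<\Lambda$ act cocompactly on a convex set $C$. There is $\lambda$ such that, for every $\ve>0$, there is a hyperbolic manifold $W$ with charts in $\Lambda$ and virtually special groups, with the following property. It has a $\lambda$-controlled compact convex core $C_W$ that contains an embedded cover of $C/\Delta$, of some degree $m\geq1$, and
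$$\vol\bigl(\cN_1(C_W)\setminus C_W\bigr)\leq\ve m.$$
\end{proposition}

\begin{proof}
Take the sets $Q_\alpha$ and signs $s_\alpha$ of Lemma~\ref{fence}. We shall construct a system with many marks, and embed each foam $\Phi(Q_\alpha)$ in an almost closed manifold. The complements of the polytopes $P(Q_\alpha)$ will then cancel the boundary of $P(C)$.

Consider the indices $\alpha$, together with the strata that meet some $\cL(Q_\alpha)$. Write $\alpha<\sigma$ if $\sigma$ meets $\cL(Q_\alpha)$, and $\sigma<\tau$ if $\sigma\subsetneq\tau$. Put $Y_\alpha=\hn$. Choose elements $y_\alpha\in G'$ equivariantly. Choose $\mathcal V$ and $\Omega$ so that $H_i\in\omega(y)$ whenever $i\in\sigma>\alpha$ and $d(y,y_\alpha)\leq1$. Choose $L$ so that $d(y_\alpha,y_{\alpha'})\leq L-3$ whenever $\alpha,\alpha'<\sigma$. Replace $\Delta$ by a finite index subgroup contained in $\Lambda_1$, so deep that the elements comparable to any given one lie in different orbits. All constructions below are $\Delta$-equivariant.

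\medskip\noindent\emph{Step 1. Complexes $X_\sigma$ that lie over all the $X_\alpha$ with $\alpha<\sigma$.}
Let each $X_\alpha$ be the complex $X$ of Proposition~\ref{bulk}. We define $X_\sigma$ in increasing order of $\sigma$. Each of its sheets will lie over a sheet of $X_\xi$ for every $\xi<\sigma$, coherently. For a family of sets attached to sheets of $X_\xi$, its \emph{multiplicity over $X_\xi$} is the largest weight of members attached to one sheet and meeting one unit ball.

Consider the coherent tuples $t=(t_\xi)_{\xi<\sigma}$ of sheets. Fix one $\alpha<\sigma$. Let $Z_t$ be the intersection in $t_\alpha$ of the hyperplanes $H_i$, $i\in\sigma$, when they are all present. The quotient of $\bigsqcup_tZ_t$ by $\Lambda_\sigma$ is an infinite narrow complex. Weight it by the product of the weights introduced at the stages $\xi<\sigma$.

Call a site good if every $t_\xi$ is $r_\nu$-complete at its location, where $r_\nu\to\infty$ slowly. At a good site, take a fixed Lipschitz function of the diameter of the germs of the sheets $t_{\alpha'}$, $\alpha'<\sigma$. Let it equal $1$ up to diameter $L-1$, and $0$ beyond $L$. Let $w$ be the minimum of this function and $1/r_\nu$ times the number of steps to a site that is not good. Put $w=0$ elsewhere. Then $w$ has finite support by (A1), and it changes by $o(1)$ between neighbors. Theorem~\ref{approx} defines $X_\sigma$. For $\xi<\sigma$ and fixed $r$:
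\begin{enumerate}
\item[(a)] The underlying sheet of $X_\xi$ is $r$-complete at every location of $X_\sigma$, once $\nu$ is large.
\item[(b)] The sites of $X_\sigma$ have bounded multiplicity over $X_\xi$. Those at which $X_\sigma$ is not $r$-complete have multiplicity $o(1)$.
\end{enumerate}
To see (b), fix a sheet of $X_\xi$ and a unit ball. By (A1) and the bound $L$, boundedly many translates of $Y_\sigma$ are involved. The remaining sheets $t_{\alpha'}$ have germs in a compact set, so they have bounded total weight. Every later stage contributes a bounded factor, since its multiplicity is at most $1+o(1)$. The second assertion follows in the same way from the uniform bound on deficient sites in Theorem~\ref{approx}.

\medskip\noindent\emph{Step 2. The marks.}
As marks, take the coherent, $\Delta$-equivariant choices of a sheet of every $X_\xi$ that satisfy two conditions. Each sheet is complete on a slowly growing ball about $P(Q_\alpha)$ or $o_\sigma$. The germs of the sheet of $X_\alpha$ there are within $1$ of $y_\alpha$. Give the marks the product weight.

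By equidistribution, the choices for each $X_\alpha$ have weight bounded above and below. For such choices $w=1$ near $o_\sigma$, so each later stage contributes a factor $1+o(1)$. Thus the marks have total weight bounded below, and bounded multiplicity over every $X_\xi$.

\medskip\noindent\emph{Step 3. The manifolds $M_\xi$.}
We construct these in order of increasing dimension, ending with the $n$-manifolds $M_\alpha$. In dimension zero, $M_\xi$ is the set of marks. In positive dimension it will come from a cover of $X_\xi$ of bounded weighted degree, by deleting carriers of multiplicity $o(1)$. Its core will be the hull of that complex. By (b), the core of $M_\tau$ then has bounded multiplicity over each $X_\xi$ with $\xi<\tau$. The boundary of that core has multiplicity $o(1)$.

Suppose that the $M_\tau$ with $\tau>\xi$ have been constructed. Let $\Phi$ be $\Phi_\xi$ if $\xi$ is a stratum, and $\Phi(Q_\alpha)$ if $\xi=\alpha$. Let $U$ be the developed image of a component of $\Phi$, and let $U_0$ be the hull given by Lemma~\ref{foam}(\ref{f2}). The marks and the manifolds $M_\tau$ assign one sheet of $X_\xi$ to $U$. By (a), this sheet is complete to any fixed distance from $U_0$.

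Mark the hyperplanes of the sheet that meet $U$ and have distance between $K_1$ and $2K_1$ from $U_0$, where $K_1$ is a large constant. Each has bounded projection to $U_0$. By (S2), it passes within bounded distance of the boundary of the core of some $M_\tau$. By (S2) and (A2), every long segment in a lift of $M_\tau$, running from a point to its projection on the core, is crossed almost orthogonally by a marked hyperplane.

For a larger constant $K_2$, let $\wt A$ be the convex subcomplex of the sheet that lies on the same side as $U_0$ of every hyperplane farther than $K_2$ from $U_0$. It contains all sites located within $K_2-K$ of $U_0$. By (A2), all its sites are located at bounded distance from $U_0$. Its chords stay near $U_0$, where $h$ is bounded, so they are short and its valence is bounded. The quotients form an immersion $A\to X_\xi$ of bounded weighted multiplicity. Its marked hyperplanes have multiplicity $o(1)$.

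Apply Proposition~\ref{pack}, and delete the open carriers of the hyperplanes containing marked ones. When $\xi=\alpha$, also split each vertex according to the classes of its edges that are connected by steps of bounded length. Take this length large enough that no square and no vertex of $A$ is split. Keep the components that contain a cover of a foam, and let $M_\xi$ be the corresponding quotients of $Y_\xi$.

The new core lies within bounded distance of the inner side of each marked hyperplane. Therefore
$$U\cap\cN_r(\text{core})\subset\cN_{r+K}(U_0)\qquad\text{for all }r,$$
with $K$ independent of $K_2$. This gives (S2). If two different lifts $U,U'$ come within $R_0$ of each other, then they come within $R_0+K$ of each other near the core, since both are quasiconvex and pass near it. Their hulls $U_0,U_0'$ are then within a distance independent of $K_2$. For large $K_2$, this contradicts injectivity on sites. So different lifts are far apart, and Lemma~\ref{foam} gives (S1).

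So far $M_\xi$ contains only a finite cover of $\Phi$, as a malnormal family. That suffices for $\xi=\alpha$. If $\xi$ is a stratum, consider the space built from a neighborhood of $C$, one copy for each mark, modulo $\Delta$, by attaching the manifolds already constructed. By Lemma~\ref{foam}(\ref{f3}) and separability, it has finite regular covers that induce arbitrarily deep covers of $\Phi$. By Theorem~\ref{special}(\ref{sp4}), a sufficiently deep one is also induced by a cover of $M_\xi$. Pass to these covers, taking copies to make the numbers of components agree, and replace the marks by their lifts. Now $M_\xi$ contains $\Phi$ itself. Conditions (S1) and (S2) persist, and the weighted multiplicities are unchanged.

\medskip\noindent\emph{Step 4. The gluing.}
Take the following cells:
\begin{itemize}
\item the cover of $P(C)/\Delta$ given by the marks;
\item for each orbit of $\alpha$ with $s_\alpha=-1$, one copy of $P(Q_\alpha)$ for each mark;
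\item for each orbit of $\alpha$ with $s_\alpha=1$, the pieces of $M_\alpha$ cut along the hypersurfaces of its foam, omitting the copies of $P(Q_\alpha)$ at the marks.
\end{itemize}
Weight the last family by the inverse of the degree of its foam over $\Phi(Q_\alpha)$, and clear denominators. As cores for that family, use the intersections with a bounded neighborhood of the core of $M_\alpha$. By Lemma~\ref{fence}(\ref{incl}), the total boundary vector is zero. Lemma~\ref{glue} gives a manifold $W$. Let $C_W$ be the convex hull of the cores.

The retraction in the proof of Lemma~\ref{glue} moves each point of $\cN_1(C_W)$ a bounded distance. So a point of $\cN_1(C_W)\setminus C_W$ comes from a point of some $M_\alpha$ that lies outside its core, at bounded distance from it. By Lemma~\ref{volume}, these points have weighted volume $o(1)$. The marks have weight bounded below, which gives the required inequality for large $\nu$.

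Finally, Lemma~\ref{volume} controls the cores of the $M_\alpha$, and $\varphi$ controls the compact cells. Across a facet these maps differ by a bounded amount, since the germs involved are within $L$ of each other. Taking barycenters as before shows that $C_W$ is $\lambda$-controlled, with $\lambda$ bounded.
\end{proof}

\section{The proofs of Theorems~\ref{embed}, \ref{umbilic} and~\ref{lattice}.}\label{secfinal}

\begin{theorem}\label{main}
Let $n\geq2$ and let $\Lambda$ be suitable. Let a discrete torsion-free group $\Delta<\Lambda$ act cocompactly on a convex set $C$. Then $\Delta$ lies in a torsion-free subgroup $\Gamma<\Lambda$ that is a cocompact lattice in ${\rm O}^+(n,1)$, and $C/\Delta$ embeds in $\hn/\Gamma$. If $\Delta$ is virtually special, then $\Gamma$ can be chosen virtually special.
\end{theorem}

\begin{proof}
We use induction on $n$. We first construct a $\Lambda$-equivariant system on all strata, with one mark and with every $M_\sigma$ closed. We proceed by increasing $d=\dim Y_\sigma$. For $d=0$, take a point. For $d=1$, the group $\Lambda_\sigma$ contains a translation by Dirichlet's unit theorem, and we take a long closed geodesic.

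For $d\geq2$, the group $\Lambda_\sigma$ is suitable, because the hyperplanes are admissible. By Lemma~\ref{foam}, the group of $\Phi_\sigma$ is convex cocompact and virtually special. By induction, it lies in a virtually special cocompact lattice inside $\Lambda_\sigma$. By separability, we may pass to a finite index subgroup in whose quotient a large neighborhood of $\Phi_\sigma$ embeds. That quotient is $M_\sigma$.

For this system, boundary vectors lie in a fixed finite-dimensional rational vector space. Indeed, there are finitely many orbits of types, and each function is constant on the components of $M_i\setminus\bigcup_jM_{\{i,j\}}$. Let $\mathcal B$ be the span of the vectors $b(P(C')/\Delta')$, over all fenced convex sets whose group $\Delta'<\Lambda$ is virtually special. Let $\mathcal K$ be the cone of nonnegative rational combinations of boundary vectors of compact cells with virtually special groups. We claim that $\mathcal B\subset\mathcal K$.

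Fix one of the spanning cells $P=P(C')/\Delta'$. By Lemma~\ref{foam}, the group of its foam is convex cocompact and virtually special. Apply Proposition~\ref{insert} to a convex neighborhood of that foam. Surround the resulting core $C_W$ by a fence, whose radius depends only on $\lambda$. By Lemma~\ref{fence}(\ref{count}), the fenced manifold has a boundary vector $v\in\mathcal B$ of norm at most $K\ve m$, with $K$ independent of $\ve$. Cut this manifold along the hypersurfaces of the embedded cover of the foam. Among the resulting cells is a cover of $P$ of degree $m$. The other cells have total boundary vector $v-m\,b(P)$.

Dividing by $m$ and letting $\ve\to0$, we see that $-b(P)$ lies in the closure of $\mathcal K\cap\mathcal B$. The vector $b(P)$ lies in this cone too. So the cone is dense in $\mathcal B$. A dense convex cone in a finite-dimensional rational vector space is the whole space, and the claim follows.

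Now consider $\Delta$, and fence $C$ with a large radius. By Lemma~\ref{fence}(\ref{incl}), the vector $b(P(C)/\Delta)$ is a signed sum of the boundary vectors of the polytopes $P(Q_\alpha)$. It therefore lies in $\mathcal B$, and its negative lies in $\mathcal K$. Clear denominators and apply Lemma~\ref{glue}(\ref{g2}). We obtain a closed hyperbolic manifold, with charts in $\Lambda$, that contains $P(C)/\Delta$. The holonomy group of that component is the required $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}]
For $n\geq3$, every lattice is conjugate to a group with algebraic entries, by local rigidity \cite{GR,Rag}. So item~1 implies item~2, and clearly item~3 implies item~1.

Suppose that $\Delta$ has algebraic entries. Since it is finitely generated, they lie in the ring of $S$-integers of a real number field. Adjoin a totally real cubic field that is linearly disjoint from this field. The new field has at least three real places, and the standard form has signature $(n,1)$ at each of them. Thus $\Delta$ lies in a suitable group $\Lambda$. Apply Theorem~\ref{main}, with $C/\Delta$ containing the given compact set.
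\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
After conjugation, $\pi_1(M)<{\rm O}^+(n,1)$ has algebraic entries. Let it act on $\mathbb H^{n+1}$, fixing the last coordinate. It is convex cocompact there, and the quotient is the warped product $M\times\mathbb R$. By Theorem~\ref{lattice}, $M\times[-T,T]$ embeds in a closed hyperbolic manifold. If $M$ is orientable, this collar lifts to the orientation cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{umbilic}]
By the Gauss equation, a totally umbilic hypersurface with mean curvature $H\in[0,1)$ has constant curvature $H^2-1<0$. So it admits a hyperbolic metric.

Conversely, let $M$ admit a hyperbolic metric. If $n=2$, choose one with algebraic holonomy, for example by pairing the sides of a regular polygon. The preceding proof then applies for every $n\geq2$. Take $T>\tanh^{-1}(H)$. The parallel hypersurface at distance $\tanh^{-1}(H)$ from $M$ is embedded, diffeomorphic to $M$, and totally umbilic with mean curvature $H$.
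\end{proof}

\end{document}
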